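# Rank one lattices acting on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract**

If $\Gamma$ is a lattice in $Sp(m,1)$ with $m\ge2$, or in $F_4^{-20}$, Zimmer's programme predicts that its actions on manifolds of small dimension are finite or of algebraic origin. We study holomorphic actions on compact Kähler manifolds, assuming neither that $\Gamma$ is cocompact nor that it preserves a measure. For $F_4^{-20}$, we prove that every action in dimension less than 15 has finite image, and this bound is sharp. For $Sp(m,1)$, we prove that an action in dimension at most $2m+2$ which is infinite on cohomology comes from a complex torus of dimension $2m+2$. The proofs attach a closed positive current to almost every boundary point of the symmetric space. Either these currents depend linearly on their cohomology classes, or they yield so many independent peak functions that the dimension must be large.

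## 0. Introduction

Let $X$ be a connected compact Kähler manifold of complex dimension $n$, and let $\mathrm{Aut}^0(X)$ be the identity component of its automorphism group. Throughout, $G$ is $Sp(m,1)$ with $m\ge2$, or $F_4^{-20}$. Up to local isomorphism, these are the simple Lie groups of real rank one with Kazhdan's property (T). We let $\Gamma$ be a lattice in $G$.

The linear representations of $\Gamma$ are governed by those of $G$ [10, 21], and Zimmer's programme asks for a similar description of its actions on manifolds [16]. Holomorphic actions have two evident sources, flag varieties of $G_{\mathbf C}$ and complex tori. We call an action *Kummer* if $X$ is bimeromorphic to the quotient of a complex torus by a finite group, in such a way that each element of the acting group lifts to an affine automorphism of the torus.

**Question.** *In which dimension can $\Gamma$ first act holomorphically with infinite image, and are the first actions which do not come from $\mathrm{Aut}^0(X)$ Kummer?*

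For lattices in simple groups of higher rank, Cantat [6] showed that $n$ is at least the real rank. Cantat and Zeghib [9] classified the actions for which the rank is $n$ or $n-1$, and found that those not coming from $\mathrm{Aut}^0(X)$ are Kummer. For smooth actions in higher rank, see [3, 1].

These results say nothing in rank one. There, Cantat's work on Kazhdan groups [7] settles the case $n\le2$. Lee and Miller [23] have recently shown that *volume-preserving* smooth actions of $\Gamma$ are isometric in real dimension less than $4m+4$, respectively 26, and finite in real dimension less than $4m$, respectively 16. We make no assumption on invariant measures.

**Theorem A.** *A holomorphic action of a lattice in $F_4^{-20}$ on a compact Kähler manifold of dimension $n<15$ has finite image.*

**Theorem B.** *Let a lattice in $Sp(m,1)$, $m\ge2$, act holomorphically on a compact Kähler manifold $X$ of dimension $n\le 2m+2$. After passing to a subgroup of finite index, either the image lies in $\mathrm{Aut}^0(X)$, or $n=2m+2$ and the action is Kummer.*

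In the first alternative of Theorem B, an infinite image forces $Sp(2m+2,\mathbf C)$ to act non-trivially on $X$, by (1.1). For $F_4^{-20}$ we answer only the first half of the Question. One expects that an action which is infinite on cohomology needs $n\ge26$, and we do not prove this.

In Section 1 we find a $G$-orbit of nef classes. In Section 2 we represent almost all of these classes by positive currents, in the manner of Cantat [5] and Filip and Tosatti [15] for K3 surfaces. An invariant differential operator measures the failure of the currents to depend linearly on their classes, and we show that this failure is bounded. In Section 3 we assume that it vanishes, and obtain a representation of $G$ of dimension at most $n$. In Section 4 we assume that it does not, and bound $n$ from below by counting Monge–Ampère mass (4.5). This proves Theorem A. Theorem B is proved in Section 5, which is the only place where cocycle superrigidity is used.

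Two examples show that the dimensions in the theorems are the right ones.

*Example 1.* The group $F_4(\mathbf C)$ has flag varieties of dimension 15. Every lattice in $F_4^{-20}$ acts on them with infinite image.

*Example 2.* Let $\mathcal O\subset\mathbf H$ be the ring of quaternions with integer coordinates. The matrices in $Sp(m,1)$ with entries in $\mathcal O$ form a lattice. It acts on $\mathbf H^{m+1}/\mathcal O^{m+1}$, which is a complex torus of dimension $2m+2$ for right multiplication by $i$.

## 1. The action on cohomology

Let $K\subset G$ be a maximal compact subgroup and $o$ the base point of $G/K$. Choose $H\in\mathfrak g$, orthogonal to $\mathfrak k$, such that $\mathrm{ad}\,H$ has eigenspaces $\mathfrak g_{-2},\dots,\mathfrak g_2$. The pair $(\dim\mathfrak g_1,\dim\mathfrak g_2)$ is $(4m-4,3)$ or $(8,7)$, and we put
$$Q=\dim\mathfrak g_1+2\dim\mathfrak g_2=4m+2\ \text{ or }\ 22 .$$
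Let $A$ be the group of the $a_t=\exp tH$, and scale the metric so that $a_to$ has unit speed. Put
$$M=Z_K(H),\quad N=\exp(\mathfrak g_{-1}+\mathfrak g_{-2}),\quad N^+=\exp(\mathfrak g_1+\mathfrak g_2),\quad P=MAN^+ .$$
We write $\eta\in N$ as $\exp(\eta_1+\eta_2)$ and set $\delta_r\eta=\exp(r\eta_1+r^2\eta_2)$, so that $a_t\eta a_{-t}=\delta_{e^{-t}}\eta$. A Carnot ball of radius $r$ in $N$ has volume proportional to $r^Q$.

The group $M$ is $Sp(1)\times Sp(m-1)$ or $Spin(7)$. The stabiliser $M_Z$ of any $Z\in\mathfrak g_{\pm2}$ contains $Sp(m-1)$, respectively a copy of $Spin(6)=SU(4)$. It is therefore transitive on the unit sphere of $\mathfrak g_{-1}$.

We use freely the Borel density theorem and the theorems of Moore and Howe–Moore [27]. We also use the fact that a bounded matrix coefficient of a finite-dimensional representation of $G$ is constant; indeed it is polynomial along unipotent one-parameter subgroups, and these generate $G$. The letters $C$ and $c$ denote positive constants which may change from line to line.

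We may assume that $\Gamma$ is torsion free. It acts on functions, currents and classes by push-forward. By superrigidity, in the form given in [18, Theorem 3.7], its action on $W=H^{1,1}(X,\mathbf R)$ is $\gamma\mapsto\pi(\gamma)\kappa(\gamma)$. Here $\pi$ is a representation of $G$, and $\kappa$ has dense image in a compact group $\Sigma$ commuting with $\pi(G)$. By Borel density, $G$ preserves the intersection form on $W$.

**Proposition 1.1.** *If $\pi$ is trivial, a subgroup of finite index in $\Gamma$ maps into $\mathrm{Aut}^0(X)$. If moreover the image is infinite, then $G_{\mathbf C}$ acts non-trivially on $X$, and so $n\ge2m+1$, respectively $n\ge15$.*

*Proof.* We follow [6]. The action on $W$ is bounded. So is the action on $H^{2,0}$, as one sees from the norm $\int\sigma\wedge\bar\sigma\wedge\omega^{n-2}$, where $\omega$ is a Kähler form. Hence the action on $H^2(X,\mathbf Z)$ is finite, and the first claim follows from [19, 25].

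By the same references, $\mathrm{Aut}^0(X)$ is an extension of a torus by a linear algebraic group. By property (T), a subgroup of finite index maps into the linear part. If the image is infinite it is not virtually solvable, so the identity component of its Zariski closure has a simple quotient. The image in this quotient becomes unbounded under some embedding of its field of definition in a local field. By [10, 21] the quotient therefore has Lie algebra $\mathfrak g_{\mathbf C}$, and Levi's theorem gives the action of $G_{\mathbf C}$. Finally, the least codimension of a proper subalgebra of $\mathfrak g_{\mathbf C}$ is $2m+1$, respectively 15. ∎

From now on $\pi$ is non-trivial, and $2k>0$ is the largest eigenvalue of $H$ on $W$. The norm of $g\in G$ on $W$ is then comparable to $e^{2k\,d(o,go)}$. The next result is a variant of the invariant cone construction in [9, Section 4].

**Lemma 1.2.** *There is a class $v\ne0$, fixed by $M$, $N^+$ and $\Sigma$, such that $Hv=2kv$ and $gv$ is nef for all $g\in G$.*

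*Proof.* The group $\Gamma$ is a lattice in $\hat G=G\times\Sigma$, and $a_t$ is ergodic on $\Gamma\backslash\hat G$. Choose $g\in\hat G$ with dense backward orbit. Choose a Kähler class $\omega$ such that the component $v'$ of $g^{-1}\omega$ in the top eigenspace of $H$ is non-zero. Given $h\in\hat G$, take $\gamma_jga_{-t_j}\to h$ with $t_j\to\infty$. Then
$$e^{-2kt_j}\gamma_j\omega=(\gamma_jga_{-t_j})\,e^{-2kt_j}a_{t_j}g^{-1}\omega\longrightarrow hv',$$
so $hv'$ is nef. Let $v$ be the average of $v'$ over $M\times\Sigma$. It is non-zero because the nef cone contains no line. ∎

Let $V$ be the span of $Gv$, and $\mathcal C\subset V$ the closed convex cone generated by $Gv$. The group $\Gamma$ acts on $V$ through $G$. The module $V_{\mathbf C}$ is irreducible with highest weight $k\varpi$, where $\varpi$ is the fundamental weight attached to $P$, for which $\varpi(H)=2$. In particular $k$ is an integer.

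Let $R$ be the ring generated by $W$, modulo numerical equivalence. Call an element of $R$ *positive* if it is a limit of positive multiples of products of Kähler classes. The following lemma is essentially due to Dinh and Sibony [14].

**Lemma 1.3.** *Let $x,y\in W$ and $\Theta\in R$. Suppose that $\Theta$, $\Theta x$ and $\Theta y^2$ are positive, that $\Theta x\neq0$, and that $\Theta x^2=\Theta xy=0$. Then $\Theta y$ is a multiple of $\Theta x$.*

*Proof.* We may assume that $l=n-2-\deg\Theta\ge0$. Take Kähler classes $\omega_0,\dots,\omega_l$. By the mixed Hodge index theorem [13], the bilinear form $b$ on $W$ defined by $\Theta\omega_1\cdots\omega_l$ has at most one positive eigenvalue. Since $b(x,x)=0<b(x,\omega_0)$, it is negative semi-definite on the orthogonal complement of $x$ and $\omega_0$.

With $\lambda=b(y,\omega_0)/b(x,\omega_0)$, the class $y-\lambda x$ lies in this complement and has non-negative square. It therefore lies in the kernel of $b$, and so $\lambda$ is independent of $\omega_0$. Being symmetric in the $\omega_i$, it is constant. ∎

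Fix a Kähler form $\omega$ and an interior point $y_0$ of $\mathcal C$. Let $d\le n$ be the largest integer with $y_0^d\ne0$ in $R$, and put $f(y)=y^d\omega^{n-d}$ for $y\in V$.

**Lemma 1.4.** *(a) The polynomial $f$ is $G$-invariant. (b) We have $n\ge2k+1$.*

*Proof.* (a) Products of $d$ interior points of $\mathcal C$ are non-zero in $R$, and products of $d+1$ vanish. Changing one factor at a time, we see from (1.3) that the former are all proportional. They span a $G$-invariant line, on which $G$ acts trivially.

(b) Take an $\mathfrak{sl}_2$-triple $(Y^+,2H,Y^-)$ with $Y^\pm\in\mathfrak g_{\pm1}$. Write $v(s)=\exp(sY^-)v=\sum_{j=0}^{4k}s^je_j$. This class is nef, and $Y^+e_j=(4k-j+1)e_{j-1}$.

Call $(\Theta,i)$ *admissible* if $\Theta$ is positive, $Y^+\Theta=0$, $\Theta e_j=0$ for $j<i$, and $\Theta e_i\ne0$. The pair $(1,0)$ is admissible. For an admissible pair, every $\Theta e_i^l$ is killed by $Y^+$. It is also positive, because $\Theta e_i^{l+1}=\lim_{s\to0^+}s^{-i}\Theta e_i^l\,v(s)$.

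Suppose $i\le4k-2$. Take the largest $l$ with $\Theta e_i^l\ne0$, and put $\Theta'=\Theta e_i^{l-1}$. Assume that $\Theta'e_ie_{i+1}=\Theta'e_ie_{i+2}=0$. Then
$$\Theta'v(s)^2=s^{2i+2}\,\Theta'e_{i+1}^2+O(s^{2i+3}),$$
so $\Theta'e_{i+1}^2$ is positive. By (1.3), $\Theta'e_{i+1}$ is a multiple of $\Theta'e_i$. Applying $Y^+$ gives $\Theta'e_i=0$, a contradiction.

Hence $(\Theta'e_i,i')$ is admissible for $i'=i+1$ or $i+2$. This step can be made $2k$ times, and it raises $\deg\Theta$ each time. ∎

In both theorems $n<Q$. *We may therefore assume from now on that $2k+1<Q$.*

## 2. Boundary currents

Put $s(g)=d(go,\Gamma o)$. Choose a Borel $\Gamma$-equivariant map $g\mapsto\gamma(g)\in\Gamma$ such that $\gamma(g)o$ is a nearest orbit point to $go$. If $\Gamma$ is cocompact, then $s$ is bounded and the next lemma is trivial.

**Lemma 2.1.** *(a) The function $e^{\lambda s}$ is integrable on $\Gamma\backslash G$ for $\lambda<Q$.*

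*(b) For $g\in G$ and $h$ in a fixed compact set, there is a chain $\gamma(g)=\gamma_0,\dots,\gamma_l=\gamma(gh)$ with $l\le Ce^{s(g)}$, with $d(\gamma_io,go)\le s(g)+C$, and with all $\gamma_i^{-1}\gamma_{i+1}$ in a fixed finite set.*

*Proof.* By [20] there is an invariant family of disjoint horoballs, missing $\Gamma o$, with cocompact complement. The section of a cusp at depth $t$ has volume proportional to $e^{-Qt}$, which gives (a).

For (b) we may suppose that $go$ lies in one of the horoballs, at depth $t=s(g)+O(1)$. Identify the horosphere with $N$, so that the point nearest to $go$ is the identity. The distance from $go$ to $\eta$ is $t+2\log^+(e^{-t}|\eta|)+O(1)$, where $|\eta|$ is the Carnot norm. So $\gamma(g)o$ and $\gamma(gh)o$ are at bounded distance from points with $|\eta|\le Ce^t$. Join these points to the identity by shortest horizontal paths, and choose nearby orbit points at unit intervals. ∎

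Give $C^0(X)/\mathbf R$ the oscillation norm, which is $\Gamma$-invariant. Choose a linear map $\theta$ assigning to each $y\in V$ a smooth closed real $(1,1)$-form in that class. Put $\theta_g=\gamma(g)\,\theta\,\gamma(g)^{-1}$, and define $\beta(g',g):V\to C^0(X)/\mathbf R$ by $dd^c\beta(g',g)=\theta_{g'}-\theta_g$. Summing along the chain of (2.1), we obtain for $h$ in a compact set
$$\|\beta(gh,g)(gy)\|\le C\sum_i|\gamma_i^{-1}gy|\le Ce^{(2k+1)s(g)}|y|.\tag{$\dagger$}$$

**Proposition 2.2.** *The limit $u(g)=\lim_{j\to\infty}\beta(ga_j,1)(gv)$ exists on a conull subset of $G$, invariant under $\Gamma$ on the left and $P$ on the right. Put $T_g=\theta(gv)+dd^cu(g)$.*

*(a) The function $u(g)$ is Hölder continuous, $T_g\ge0$, and $T_{\gamma g}=\gamma T_g$. Moreover $u(gba_t)=e^{2kt}u(g)$ for $b\in MN^+$.*

*(b) The function $\|u(g)-\beta(g,1)(gv)\|$ is $\Gamma$-invariant and integrable on $\Gamma\backslash G$.*

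*Proof.* Take the set of $g$ with $\sum_{i\le j}e^{s(ga_i)}=O(j)$. It is conull by Birkhoff's theorem, and it has the stated invariance. Since $gv=e^{-2kj}ga_jv$, the estimate $(\dagger)$ bounds the $j$-th increment of our sequence by
$$Ce^{-2kj}e^{(2k+1)s(ga_j)}.$$
This gives exponentially fast convergence, and with (2.1)(a) it gives (b). The same estimate gives the transformation law under $b\in P$, because $a_{-j}ba_j$ stays bounded. The equivariance under $\Gamma$ is clear.

By (2.1)(b), the element $\gamma_j=\gamma(ga_j)$ has word length $O(j)$. The $j$-th term of the sequence therefore has Lipschitz constant $e^{O(j)}$, and so the limit is Hölder continuous.

For positivity, pass to a subsequence along which $s(ga_j)$ is bounded. The nef classes $y_j=\gamma_j^{-1}ga_jv$ then lie in a compact set. Given $\epsilon>0$, there are uniformly bounded functions $\varphi_j$ with $\theta(y_j)+\epsilon\omega+dd^c\varphi_j\ge0$. Apply $e^{-2kj}\gamma_j$ and pass to a limit. We obtain $T_g+\epsilon S_\epsilon\ge0$, where $S_\epsilon$ is a limit of the forms $e^{-2kj}\gamma_j\omega$. These have bounded mass, by the choice of $k$, so we may let $\epsilon\to0$. ∎

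We now differentiate with respect to $g$. Left-invariant differential operators act on distributions having the transformation law in (a) through the module $U(\mathfrak g)\otimes_{U(\mathfrak p)}\mathbf Rv\cong U(\mathfrak n)$. Grade this module by giving $\mathfrak g_{-j}$ degree $j$, and let $J$ be the kernel of its map to $V$.

Let $Y_0\in\mathfrak g_{-1}\otimes\mathbf C$ be a root vector for the negative of the simple root defining $P$. By the standard presentation of irreducible modules, $Y_0^{k+1}$ generates $J_{\mathbf C}$. Thus $J=U(\mathfrak n)J_0$, where $J_0$ is the part of degree $k+1$, and the complexification of $J_0$ is spanned by the $M$-translates of $Y_0^{k+1}$.

Put $E=J_0^*$, and define an $E$-valued operator by $(D\varphi)(Y)=Y\varphi$. It commutes with left translations, and
$$(D\varphi)(gba_tb')=e^{(k-1)t}\,b^{-1}(D\varphi)(g)\qquad(b\in M,\ b'\in N^+).$$
Since $J$ contains all elements of large degree, a solution of $D\varphi=0$ is a polynomial on $N$, determined by a linear form on $U(\mathfrak n)/J=V$. Hence:

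$(*)$ *On a connected open subset of $N$, the solutions of $D\varphi=0$ are the functions $\eta\mapsto\ell(\eta v)$ with $\ell\in V^*$.*

For $x,x'\in X$ put $u_{xx'}(g)=u(g)(x)-u(g)(x')$. This is a locally integrable function on $G$.

**Proposition 2.3.** *One of the following holds.*

*(i) (The linear case.) There is a linear $\Gamma$-equivariant map $T$ assigning to $y\in V$ a closed $(1,1)$-current of class $y$ with continuous potentials, and $T(y)\ge0$ for $y\in\mathcal C$.*

*(ii) (The non-linear case.) We have $k=1$, and the $Du_{xx'}$ are uniformly bounded in $L^\infty(G,E)$ and not all zero.*

*Proof.* Take $Y\in J_0$ and a test function $\chi$ on $N$ of integral one. Put
$$\Psi(g)=\int_Nu(g\eta)\,Y^*\chi(\eta)\,d\eta,$$
where $Y^*$ is the formal adjoint. As $Yv=0$, we have $\int\eta v\,Y^*\chi\,d\eta=0$. We may therefore subtract $\beta(g,1)(g\eta v)$ from $u(g\eta)$ in the integral. Then $(\dagger)$ and (2.2)(b) show that $\|\Psi\|$ is an integrable function on $\Gamma\backslash G$. Now
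$$\int_N(Yu)(ga_t\eta a_{-t})\,\chi(\eta)\,d\eta=e^{(1-k)t}\,\Psi(ga_t),$$
and the left side tends to $Yu$ as a distribution when $t\to\infty$.

If $k\ge2$, the right side tends to zero in $L^1_{\rm loc}$, so $Du_{xx'}=0$. If $k=1$, the mixing of $a_t$ shows that $\|\Psi(ga_t)\|$ tends weakly to its mean over $\Gamma\backslash G$. This mean then bounds $|Yu_{xx'}|$.

Suppose finally that all the $Du_{xx'}$ vanish. By $(*)$, the formula
$$T\Big(\int\chi(g)\,gv\,dg\Big)=\int\chi(g)\,T_g\,dg\qquad(\chi\in C_c(G))$$
is unambiguous, and it defines the map in (i). ∎

## 3. The linear case

Here we pass from intersection numbers to linear algebra at a point.

**Theorem 3.1.** *In the linear case, $\mathfrak g$ has a non-trivial representation on $\mathbf C^d$, and $V$ embeds equivariantly in the hermitian $d\times d$ matrices. In particular $n\ge d\ge2m+2$, respectively $n\ge d\ge 26$.*

*Proof.* Wedge products are taken in the sense of [2]. Since $f(y_0)>0$, there are a coordinate ball and a test function $\chi\ge0$ on it with
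$$\int\chi\,T(y_0)^d\wedge\prod_{j>d}i\,dz_j\wedge d\bar z_j>0 .$$
With $y\in\mathcal C$ in place of $y_0$, this integral is at most $Cf(y)$.

Smooth the $T(y)$ by convolution at scale $\epsilon$, and let $L_{\epsilon,z}(y)$ be the upper left $d\times d$ block of the resulting form at $z$. It is linear in $y$, and positive semi-definite for $y\in\mathcal C$. As the potentials converge uniformly, $\int\chi\det L_{\epsilon,z}(y)\,dz$ converges to a fixed multiple of the integral above.

Let $\mathcal L$ be the compact set of linear maps $L$ from $V$ to hermitian matrices with $L(\mathcal C)\ge0$ and $L(y_0)=I$. Multiplying $L_{\epsilon,z}$ on both sides by $L_{\epsilon,z}(y_0)^{-1/2}$ gives a point of $\mathcal L$. Push the measure $\chi\det L_{\epsilon,z}(y_0)\,dz$ forward to $\mathcal L$, and take a weak limit. We obtain a non-zero measure $\lambda$ with
$$\int_{\mathcal L}\det L(y)\,d\lambda(L)\le Cf(y)\qquad(y\in\mathcal C).$$

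Fix $L$ in the support of $\lambda$. In the finite-dimensional space of forms of degree $d$, the barycentre of a measure lies in the relative interior of the convex hull of its support. As all our determinants are non-negative on $\mathcal C$, it follows that $\det L\le C'f$ on $\mathcal C$. By (1.4)(a), the matrix coefficient $g\mapsto\det L(gy_0)$ is bounded, and so it is identically one.

Let $L_g\in\mathcal L$ be obtained from $L\circ g$ by the normalisation above. The trace of a word $L_g(y_1)\cdots L_g(y_l)$ equals
$$\mathrm{tr}\,\big(L(gy_0)^{-1}L(gy_1)\cdots L(gy_0)^{-1}L(gy_l)\big).$$
This is a matrix coefficient, because $\det L(gy_0)=1$. It is bounded, because $\mathcal L$ is compact, and so it is independent of $g$.

Tuples of hermitian matrices with the same traces of words are unitarily conjugate. The closed group
$$\{(g,h)\in G\times SL(d,\mathbf C)\ :\ L(gy)=hL(y)h^*\text{ for all }y\}$$
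therefore maps onto $G$. Levi's theorem gives a homomorphism $\mathfrak g\to\mathfrak{sl}(d,\mathbf C)$ for which $L$ is equivariant. Since $V$ is irreducible and non-trivial, $L$ is injective and the homomorphism is non-trivial. ∎

## 4. The non-linear case

In this section we assume (2.3)(ii). For $e\in E$, define $\Phi_e\in L^\infty(G,E)$ on the open cell $NP$ by
$$\Phi_e(\eta bb')=b^{-1}e\qquad(\eta\in N,\ b\in M,\ b'\in AN^+).$$
The group $G$ acts on such functions by left translation, and $b\Phi_e=\Phi_{be}$ for $b\in M$. Let $w\in K$ represent the non-trivial element of the Weyl group.

**Lemma 4.1.** *Let $e\ne0$. (a) No group $M_Z$ fixes $e$. The orbit $Me$ has dimension at least 3 for $Sp(m,1)$, and at least 7 for $F_4^{-20}$.*

*(b) The stabiliser of $\Phi_e$ in $G$ is $M_eAN$.*

*Proof.* (a) The vector $Y_0$ has non-zero weight for a maximal torus of $M$, so it is isotropic for the invariant quadratic form. Thus $E\cong J_0$ consists of trace-free symmetric endomorphisms of $\mathfrak g_{-1}$. A group which is transitive on the unit sphere fixes no such endomorphism except zero.

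Some eigenspace of $e$ has at most half the dimension of $\mathfrak g_{-1}$, and its $M$-translates cover $\mathfrak g_{-1}$. So $\dim Me\ge\frac12\dim\mathfrak g_{-1}$, which suffices for $m\ge3$. For $m=2$, the group $M$ acts as $SO(4)$ and the claim is clear. In $Spin(7)$, a closed subgroup of codimension at most 6 contains a conjugate of $Spin(6)$, and so cannot fix $e$.

(b) The stabiliser contains $AN$. If it were not contained in $MAN$, it would contain a second conjugate of $N$, and hence all of $G$. Then $M$ would fix $e$. ∎

The next step is a zooming argument of the kind used by Sullivan and Tukia for measurable conformal structures; see [26].

**Proposition 4.2.** *There are $e_0\ne0$ in $E$ and points $x(\zeta,e)\in X$, for $\zeta\in N$ and $e\in Me_0$, such that*
$$Du_{x(\zeta,e)\,x(\zeta',e')}=\zeta w\Phi_e-\zeta'w\Phi_{e'} .$$

*Proof.* Fix a non-empty countable $\Gamma$-invariant set $X_0\subset X$. Let $\Phi(x)(g)$ be the circumcentre of the bounded set $\{Du_{xx'}(g):x'\in X_0\}\subset E$. Then
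$$\Phi(x)-\Phi(x')=Du_{xx'},\qquad\Phi(\gamma x)=\gamma\Phi(x),$$
and $\Phi(x)$ transforms under $P$ as $\Phi_e$ does. The map $\Phi$ is bounded in $L^\infty$ and weak-$*$ continuous, so $\Phi(X)$ is weak-$*$ compact.

Take $x$ with $\Phi(x)\ne0$. Choose $g$ such that its forward $a_t$-orbit is dense in $\Gamma\backslash G$, and such that the identity is a Lebesgue point of $\eta\mapsto\Phi(x)(g\eta)$, for Carnot balls, with value $e_0\ne0$. Given $h\in G$, take $h_j=\gamma_jga_{t_j}\to h$ with $t_j\to\infty$. Then
$$\Phi(\gamma_jx)(h_j\eta)=\Phi(x)(ga_{t_j}\eta a_{-t_j})\longrightarrow e_0$$
in $L^1_{\rm loc}(N)$. Thus $\Phi(\gamma_jx)\to h\Phi_{e_0}$, and so $\Phi(X)$ contains the whole orbit $G\Phi_{e_0}$. ∎

We next find a primitive for $w\Phi_e$. Choose quadratic forms $q_e$ on $\mathfrak g_{-1}$, linearly and $M$-equivariantly in $e$, such that the function $\eta\mapsto q_e(\eta_1)$ has image $e$ under $D$. Extend this function to $NP$ by the law in (2.2)(a), translate it by $w$, and restrict the result to $N$.

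We obtain a function $U_e$, real analytic away from the identity, with $DU_e=w\Phi_e$ there. A direct calculation gives
$$U_e(\delta_r\eta)=r^2U_e(\eta),\qquad U_e(b^{-1}\eta b)=U_{w^{-1}bw\,e}(\eta)\quad(b\in M).$$
The closure of $\exp(\mathfrak g_{-2})$ in $G/P$ bounds the quaternionic or octonionic line containing the geodesic $Ao$, so it is preserved by $w$. Hence $U_e$, like $q_e$, vanishes to second order along $\eta_1=0$. By homogeneity,
$$|U_e(\eta)|\le C|e|\,|\eta_1|^2.\tag{$\ddagger$}$$

**Lemma 4.3.** *There are a test function $\sigma\ge0$ on $N$ and a number $R_0>0$ with the following property. For $e$ near $e_0$, the function*
$$p_e(Z)=\int_NU_e(\exp(-Z)\eta)\,\sigma(\eta)\,d\eta\qquad(Z\in\mathfrak g_{-2})$$
*satisfies $p_e(0)\ge2$, and $p_e(Z)\le\frac12$ for $|Z|\ge R_0$.*

*Proof.* Suppose $U_{e_0}$ were independent of $\eta_2$. It would then be a smooth function of $\eta_1$, homogeneous of degree two, and so a quadratic form. Thus $w\Phi_{e_0}$ would be $N$-invariant, contrary to (4.1)(b).

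Hence some derivative $\partial U_{e_0}$ in a central direction is non-zero. Choose a test function $\sigma'$, supported away from the identity, with $\int U_{e_0}\,\partial\sigma'=3$. Each $\partial U_e$ is homogeneous of degree zero and vanishes on $\eta_1=0$. So $\int U_e(\exp(-Z)\eta)\,\partial\sigma'(\eta)\,d\eta\to0$ as $Z\to\infty$, uniformly for bounded $e$.

Now let $\sigma''\ge|\partial\sigma'|$ be an $M$-invariant test function. The linear form $e\mapsto\int U_e(\exp(-Z)\eta)\,\sigma''(\eta)\,d\eta$ is invariant under $w^{-1}M_Zw$, so it vanishes by (4.1)(a). We may take $\sigma=\partial\sigma'+\sigma''$. ∎

The counting lemma below is a form of the usual volume bound for Seshadri constants at several points; compare [11].

**Lemma 4.4.** *Let $S$ be a closed real $(1,1)$-current with continuous potentials. Suppose $\varphi_1,\dots,\varphi_I$ have uniformly bounded Hölder seminorm, for a fixed exponent, and satisfy $S+dd^c\varphi_i\ge0$. Suppose there are points $x_i$ with $\varphi_i(x_i)=0$ and $\varphi_i(x_j)\le-\delta$ for $j\ne i$. Then, for small $\delta$,*
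$$I\le C\,(\delta^{-1}\log\delta^{-1})^n .$$

*Proof.* Let $B_i$ be a coordinate ball about $x_i$ of radius $2\rho$. We take $\rho$ to be a fixed large power of $\delta$, so that every $\varphi_j$ varies by at most $\delta/4$ on $B_i$. In particular these balls are disjoint.

Let $\psi_i$ be a small fixed multiple of $\log\max(|z|,\rho)$, cut off at a fixed distance from $x_i$. Then $\omega+dd^c\psi_i\ge0$, we have $-C\log\delta^{-1}\le\psi_i\le0$, and $(\omega+dd^c\psi_i)^n$ has mass at least $c$ on $B_i$.

Take $\epsilon=c\delta/\log\delta^{-1}$ with $\epsilon|\psi_i|\le\delta/4$. The function $\varphi=\max_i(\varphi_i+\epsilon\psi_i)$ equals $\varphi_i+\epsilon\psi_i$ on $B_i$. So the positive measure $(S+\epsilon\omega+dd^c\varphi)^n$ has mass at least $c\epsilon^n$ on each $B_i$. Its total mass is an intersection number, which is bounded. ∎

**Theorem 4.5.** *In the non-linear case, $2n\ge Q+\dim Me_0$.*

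*Proof.* By (2.2), there is a set $\mathcal G\subset N$ of positive measure on which the $u(\eta)$ are uniformly Hölder continuous. Let $\zeta_0$ be a density point of $\mathcal G$. Let $\mathcal G_0\subset\mathcal G\setminus\{\zeta_0\}$ be compact of positive measure, and put $S_0=\int_{\mathcal G_0}T_\eta\,d\eta$.

For a bounded function $\chi$ of compact support which vanishes off $\mathcal G$, put
$$[\chi]=\int\chi(\eta)\,\eta v\,d\eta,\qquad u_\chi=\int\chi(\eta)\,u(\eta)\,d\eta,\qquad\hat u_\chi(\zeta,e)=\int\chi(\eta)\,U_e(\zeta^{-1}\eta)\,d\eta .$$
If $[\chi]=0$, then $dd^cu_\chi=\int\chi(\eta)T_\eta\,d\eta$. In that case, (4.2) and $(*)$, applied on the complement of two points, allow us to fix the additive constant in $u_\chi$ so that
$$u_\chi(x(\zeta,e))=\hat u_\chi(\zeta,e).$$

*Coordinates.* Consider the functions $\hat u_\chi$ with $\chi$ supported on $\mathcal G_0$ and $[\chi]=0$. We claim that their differentials span the cotangent space of $N\times Me_0$ at $(\zeta_0,e_0)$.

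Suppose they all kill a tangent vector, which is induced by a one-parameter subgroup of $NM$. The corresponding derivative of $U_e(\zeta^{-1}\eta)$ then agrees almost everywhere on $\mathcal G_0$ with some $\ell(\eta v)$. By analyticity it does so on $N\setminus\{\zeta_0\}$. Applying $D$, we see that the subgroup fixes $\zeta_0w\Phi_{e_0}$. The tangent vector is then zero by (4.1)(b), which proves the claim.

Finitely many of these $u_\chi$ thus give a Hölder map $F:X\to\mathbf R^l$ such that $(\zeta,e)\mapsto F(x(\zeta,e))$ is a smooth embedding near a compact product neighbourhood $\mathcal U$ of $(\zeta_0,e_0)$. Its components satisfy $\pm dd^cF_a\le CS_0$.

Let $\phi$ range over a family of functions near $\mathcal U$ which is bounded in $C^2$. Then $\phi(\zeta,e)=\tilde\phi(F(x(\zeta,e)))$ on $\mathcal U$, with $\tilde\phi$ bounded in $C^2(\mathbf R^l)$. The function $\tilde\phi+C|\cdot|^2$ is convex, and on a ball containing $F(X)$ it is a supremum of affine functions of bounded slope. Hence
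$$dd^c\big(\tilde\phi\circ F+C|F|^2\big)\ge-C'S_0,$$
with constants independent of $\phi$.

*The points.* Let $r$ be small. Consider the $\zeta\in N$ for which $\zeta_1$ lies in a cubical grid of mesh $r$ and $\zeta_2$ lies in a cubical grid of mesh $R_0r^2$. Every point of $N$ is within Carnot distance $Cr$ of one of them. Put
$$\sigma_\zeta(\eta)=r^{-Q}\sigma\big(\delta_{1/r}(\zeta^{-1}\eta)\big).$$
Fix a small $\epsilon>0$. By the Lebesgue density theorem, at least $cr^{-Q}$ grid points in the first factor of $\mathcal U$ satisfy $\int_{N\setminus\mathcal G}\sigma_\zeta\le\epsilon$.

Pair these points with the members of a maximal $r$-separated subset of the second factor of $\mathcal U$. We obtain pairs $(\zeta^i,e^i)$, for $1\le i\le I$, where
$$I\ge c\,r^{-Q-\dim Me_0}.$$
Put $x_i=x(\zeta^i,e^i)$, and let $\sigma_i$ be the product of $\sigma_{\zeta^i}$ with the indicator function of $\mathcal G$.

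*The functions.* By analyticity, the map $\chi\mapsto[\chi]$ from $L^\infty(\mathcal G_0)$ to $V$ is onto. Choose uniformly bounded $\chi_i$ on $\mathcal G_0$ with $[\chi_i]=[\sigma_i]$. For a large constant $\Lambda$, the functions
$$\phi_i(\zeta,e)=\hat u_{\chi_i}(\zeta,e)-\Lambda\big(|\zeta_1-\zeta^i_1|^2+|e-e^i|^2\big)$$
are bounded in $C^2$. Define
$$\varphi_i=u_{\sigma_i-\chi_i}+\tilde\phi_i\circ F-\hat u_{\sigma_i}(\zeta^i,e^i).$$
These functions are uniformly Hölder continuous. Because $\sigma_i\ge0$, they satisfy $S+dd^c\varphi_i\ge0$ for a single current $S=C''S_0+C\,dd^c|F|^2$, independent of $i$ and $r$. Moreover
$$\varphi_i(x_j)=\hat u_{\sigma_i}(\zeta^j,e^j)-\hat u_{\sigma_i}(\zeta^i,e^i)-\Lambda\big(|\zeta^j_1-\zeta^i_1|^2+|e^j-e^i|^2\big),$$
and in particular $\varphi_i(x_i)=0$.

Let $j\ne i$. If the last bracket is non-zero, it is at least $r^2$. By $(\ddagger)$, the first two terms are $O(r^2+|\zeta^j_1-\zeta^i_1|^2)$. So $\varphi_i(x_j)\le-r^2$ once $\Lambda$ is large.

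If the bracket vanishes, then $e^j=e^i$ and $\zeta^j=\zeta^i\exp(r^2Z)$ with $|Z|\ge R_0$. By $(\ddagger)$ and (4.3),
$$\varphi_i(x_j)\le r^2\big(p_{e^i}(Z)-p_{e^i}(0)+C\epsilon\big)\le-r^2 .$$

Now (4.4) gives $r^{-Q-\dim Me_0}\le C(r^{-2}\log r^{-1})^n$, and we let $r\to0$. ∎

*Proof of Theorem A.* Suppose that $n\le14$ and that the image is infinite. By (1.1), $\pi$ is non-trivial. In the linear case, (3.1) gives $n\ge26$. In the non-linear case, (4.1) and (4.5) give $2n\ge22+7$. Both are impossible. ∎

*Remark.* The positivity of $\sigma$ is what allows points to be separated at spacing $r^2$ in the central directions. With the coordinates $F$ alone, $Q=22$ would be replaced by $\dim N=15$, and we would obtain only $n\ge11$.

## 5. Quaternionic lattices in dimension $2m+2$

We now prove Theorem B. By (1.1), we may assume that $\pi$ is non-trivial. The non-linear case would give $2n\ge4m+5$, so we are in the linear case. By (3.1) we have $d=n=2m+2$ and $k=1$.

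Identify $\mathbf C^n$ with $\mathbf H^{m+1}$, as in Example 2. Let $\langle\,,\rangle$ be the quaternionic hermitian form preserved by $G$, put $q(z)=\langle z,z\rangle$, and call $z$ *positive* if $q(z)>0$. We identify $V$ with the space of quaternionic hermitian forms $y(z)$ which are trace-free with respect to $q$. Then $Gv$ consists of the forms $|\langle\xi,z\rangle|^2$ with $\xi$ a non-zero null vector. Put $T_0(y)=dd^cy$.

A *flat chart* is a local biholomorphism $\varphi$ from an open subset of $\mathbf C^n$ to $X$ with $\varphi^*T=T_0$. We shall construct a flat chart and then extend it to $\mathbf C^n$. This overall plan is that of Cantat and Dupont [8] for surfaces.

For a continuous function $\chi$ on $X$, the matrix coefficient $g\mapsto\int\chi\,T(gy_0)^n$ is bounded, by (1.4)(a), and hence constant. So the measure $\mu=T(y_0)^n$ is $\Gamma$-invariant.

We use the cocycle superrigidity theorem of Fisher and Hitchman [17], in the following form. Let $G$ act ergodically on a probability space, and let $\alpha$ be a cocycle with values in a real linear algebraic group. Suppose that $\sup_{h\in\Omega}\log^+\|\alpha(h,\cdot)\|$ is square integrable for each compact $\Omega\subset G$. Then $\alpha$ is cohomologous to the product of a homomorphism of $G$ and a cocycle with values in a compact group centralising its image.

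Let $\mathcal S$ be the space of triples $(g,p,b)$ modulo $\Gamma$, where $g\in G$, $p\in X$, and $b:\mathbf C^n\to T_pX$ is a frame. The group $G$ acts by $(g,p,b)h=(gh,p,bh)$. The next result is an analogue, at a typical point, of the linearisation theorem of Cairns and Ghys [4] at a fixed point.

**Proposition 5.1.** *There is an ergodic $G$-invariant probability measure on $\mathcal S$ lying over any typical ergodic component of $\mu$. For almost every $p$ there is a holomorphic germ $\exp_p:(T_pX,0)\to(X,p)$, tangent to the identity and measurable in $p$, with $\gamma\circ\exp_p=\exp_{\gamma p}\circ\, d\gamma$.*

*Proof.* Fix an ergodic component of $\mu$. Apply cocycle superrigidity to the bundle of $l$-jets of holomorphic charts over $\Gamma\backslash(G\times X)$. The integrability hypothesis holds by (2.1). A reductive subgroup of the jet group is conjugate into $GL(n,\mathbf C)$, so we obtain equivariant $l$-jets of maps $\exp_p$.

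For $l=1$, the homomorphism $G\to GL(n,\mathbf C)$ is trivial or standard. Suppose it is trivial, so that the Lyapunov exponents along $X$ of the flow $a_t$ vanish. Put $\gamma_j=\gamma(ga_j)$. By Pesin's estimates, for almost every $(g,p)$, every $\epsilon>0$ and all large $j$, the map $\gamma_j^{-1}$ sends the ball $B(p,e^{-\epsilon j})$ into a coordinate ball. Since
$$T(gv)=e^{-2j}\,\gamma_jT(\gamma_j^{-1}ga_jv),$$
the current $T(gv)$ has a potential of size $O(j^2e^{-2j})$ on $B(p,e^{-\epsilon j})$. By linearity, so has $T(y_0)$. The Chern–Levine–Nirenberg inequality then gives $\mu(B(p,r))=O(r^a)$ for every $a$. Such points $p$ form a $\mu$-null set.

So for a typical component the homomorphism is standard. Haar measure on the compact centraliser gives an invariant measure on $\mathcal S$, and we take an ergodic component of it.

Two equivariant jets which first differ in degree $l\ge2$ define an equivariant map from $\mathcal S$ to $\mathrm{Hom}(\mathrm{Sym}^l\mathbf C^n,\mathbf C^n)$. By Borel density its values are $G$-invariant, and hence zero. The jets therefore fit together into formal power series $\exp_p$.

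It remains to prove convergence. The exponents of $a_t$ are $1,0,-1$, and the stable space is $b(\xi_0\mathbf H)$ for a fixed null vector $\xi_0$. On this space consider the maps $\gamma_j\circ\iota_j\circ d\gamma_j^{-1}$, where $\iota_j$ is a holomorphic chart at $\gamma_j^{-1}p$, tangent to the identity and taken from a bounded measurable family. In Pesin charts, successive maps differ by a quadratic error $e^{-2j+o(j)}$, magnified by at most $e^{j+o(j)}$. So, as in Koenigs' theorem, they converge to an entire equivariant parametrisation of the stable manifold.

Its Taylor series is the restriction of $\exp_p$. Indeed, a first discrepancy in degree $l\ge2$ would be an invariant measurable tensor whose exponents are at least $l-1$, and this contradicts recurrence.

By Fubini's theorem, for almost every $(g,p,b)$ the series $\exp_p\circ\, b$ converges on almost every null complex line. These lines have full measure in a real hypersurface of $\mathbf P^{n-1}$, so they form a non-pluripolar set. A formal power series which converges on a non-pluripolar set of lines is convergent [24]. ∎

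Let $B_r\subset\mathbf C^n$ be the ball of radius $r$ for the standard $K$-invariant norm.

**Lemma 5.2.** *Let $U$ be a continuous function on $B_r$ which is pluriharmonic on $\xi^\perp\cap B_r$ for every null vector $\xi\neq0$. Then $U$ is pluriharmonic on the positive part of $B_r$.*

*Proof.* The group generated by $G$ and the dilations is transitive on positive vectors, and it permutes the hyperplanes $\xi^\perp$. By convolution over this group, we may assume that $U$ is smooth at positive points.

At such a point $z$, the form $dd^cU$ vanishes on $z\mathbf H+\xi\mathbf H$ for every null $\xi\in z^\perp$. So $z\mathbf H$ lies in its kernel, and on $z^\perp$ it is a multiple of $dd^cq$. Being closed, it is then invariant under right multiplication by unit quaternions. But these rotate $dd^cq$ into the corresponding forms for the complex structures $j$ and $k$. The multiple is therefore zero. ∎

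**Proposition 5.3.** *There exists a flat chart.*

*Proof.* For $\tau=(g,p,b)\in\mathcal S$, put $\varphi_\tau=\exp_p\circ\, b$ and $T^\tau(y)=\varphi_\tau^*T(gy)$. Then $T^{\tau h}(y)=h^*T^\tau(hy)$. Choose $r$ such that $\varphi_\tau$ is a holomorphic embedding of $B_r$ for all $\tau$ in a set $\mathcal S_r$ of positive measure.

Fix a null vector $\xi\ne0$. The transvections along $\xi$ form a non-trivial unipotent subgroup of $G$, which fixes $\xi^\perp$ pointwise. This subgroup is ergodic on $\mathcal S$, and it does not change $\varphi_\tau|_{\xi^\perp}$. So this restriction extends to $\xi^\perp\cap B_r$ for almost every $\tau$.

Pairing $T^\tau|_{\xi^\perp}$ with a test form gives a map $\mathcal S\to V^*$ which is equivariant for the unipotent subgroup. By recurrence it is invariant, and so it is almost everywhere constant. By Fubini's theorem, the continuity of the potentials and (5.2), almost all the $T^\tau$ with $\tau\in\mathcal S_r$ therefore agree on the positive part of $B_r$. Call their common value $T'$.

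For $h$ near the identity, $\mathcal S_r\cap\mathcal S_rh^{-1}$ has positive measure. Hence $T'(y)=h^*T'(hy)$ wherever both sides are defined. In particular $T'$ is $K$-equivariant, and by averaging it has a continuous $K$-equivariant potential.

Let $\mathbf H^m$ be the positive subspace preserved by $K$, and $z_0$ a unit vector orthogonal to it. The stabiliser in $K$ of a point $z\in\mathbf H^m\setminus0$ fixes only a plane in $V^*$, spanned by evaluation at $z$ and at $z_0$. So on $\mathbf H^m\setminus0$ the potential has the form
$$\lambda(q(z))\,y(z)+\lambda_0(q(z))\,y(z_0).$$
The restriction of $T'$ to $z\mathbf H$ takes values in the part of $V^*$ fixed by the stabiliser $Sp(m-1,1)$ of $z$. This part is spanned by evaluation at $z$. So $\lambda_0\circ q$ is pluriharmonic on a punctured ball in $z\mathbf H\cong\mathbf C^2$, and $\lambda_0$ is constant.

The difference $T'(y)-dd^c(\lambda(q)y)$ now vanishes on $h\mathbf H^m$ for all $h$ near the identity. Since $m\ge2$, these subspaces contain an open set of affine complex lines through each point of $\mathbf H^m\setminus0$. So the difference vanishes near $\mathbf H^m\setminus0$. By equivariance it vanishes on the whole positive part of $B_r$, in which the level sets of $q$ are connected.

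Next we show that $\lambda$ is constant, and by averaging over dilations we may assume it smooth. Given a positive $z$, take a null $\xi$ with $\langle\xi,z\rangle\ne0$. Take $\xi'\in\xi\mathbf H\setminus0$ with $\partial q_z(\xi')=0$. The plurisubharmonic function $\lambda(q)|\langle\xi,\cdot\rangle|^2$ is constant along $z+\mathbf C\xi'$, so $\xi'$ lies in the kernel of its Levi form at $z$. The contraction of this form with $\xi'$ is $\lambda'(q)|\langle\xi,z\rangle|^2$ times that of the non-degenerate form $dd^cq$. Hence $\lambda'=0$, and $T'=\lambda T_0$ with $\lambda\ge0$.

Suppose finally that $\lambda=0$. By continuity of the potentials, $T^\tau$ then vanishes on $\xi_0^\perp\cap B_r$, and so on $\xi_0\mathbf H\cap B_r$. By recurrence under $a_t$, it vanishes on all of $\xi_0\mathbf H$. Thus through a typical point $p$ there is a non-constant entire curve on which $T(y_0)$ vanishes.

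As $y_0$ is nef and $y_0^n>0$, there is by [12] a quasi-plurisubharmonic function $\psi\le0$, up to the continuous potentials of $T(y_0)$, with $T(y_0)+dd^c\psi\ge\epsilon\omega$. Since $\mu$ does not charge pluripolar sets, we may assume $\psi(p)>-\infty$. On the entire curve $\psi$ is subharmonic and bounded above, hence constant. So $\omega$ vanishes on the curve, which is absurd.

Thus $\lambda>0$, and a linear change of variable in $\varphi_\tau$ gives a flat chart. ∎

*Proof of Theorem B.* The images of flat charts form a non-empty $\Gamma$-invariant open set $X^\circ$. Two flat charts differ locally by an isometry of the flat metric $T_0(y_0)$, whose linear part preserves all the $T_0(y)$. Such linear maps form a compact group normalised by $G$, hence centralised by $G$, and so they are the scalars of modulus one.

The germs at $0$ of flat charts therefore form a circle bundle $\mathcal F$ over $X^\circ$, of finite volume. This volume is preserved by the local translations of $\mathbf C^n$. It is also preserved by the action $\varphi\mapsto\gamma\circ\varphi\circ\gamma^{-1}$ of $\Gamma$, where the second $\gamma$ is a matrix.

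Apply Poincaré recurrence to the flow $a_t$ on $\Gamma\backslash(G\times\mathcal F)$. For almost every $(g,\varphi)$, there is an $r>0$ such that $\varphi$ extends as a flat chart to $ga_tB_r$ for arbitrarily large $t$. So it extends along the whole null line $g\xi_0\mathbf H$. We can therefore choose coordinates on $\mathbf C^n$ such that almost every germ extends as a flat chart along each coordinate axis. By Fubini's theorem, we may fix a germ $\varphi$ for which this remains true after almost every finite sequence of translations along the axes.

Suppose inductively that $\varphi$ extends meromorphically to $\mathbf C^i\times\Delta^{n-i}$, where $\Delta$ is a small disc, and is a flat chart near almost every point. It then extends to a Hartogs domain in the next variable, whose radius is infinite almost everywhere. A plurisubharmonic function equal to $-\infty$ almost everywhere is identically $-\infty$. So the envelope of holomorphy of this domain is $\mathbf C^{i+1}\times\Delta^{n-i-1}$.

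Meromorphic maps into compact Kähler manifolds extend to envelopes of holomorphy [22]. The extension is again a flat chart near almost every point, by our choice of $\varphi$. After $n$ steps we obtain a meromorphic map $\varphi:\mathbf C^n\dashrightarrow X$ which is a flat chart on an open set $\Omega$ of full measure. We take $\Omega$ to be the largest such set.

Let $\Pi$ be the discrete group of those maps $z\mapsto e^{it}z+z'$ which leave $\varphi$ invariant. By analytic continuation, two points of $\Omega$ with the same image lie in the same $\Pi$-orbit. So $\Omega/\Pi$ injects into $X^\circ$, and $\Pi$ has finite covolume. By Bieberbach's theorem, its translations form a lattice $\Pi_0$ of finite index.

The induced meromorphic map $\mathbf C^n/\Pi\dashrightarrow X$ is dominant, and it is injective on an open set of full measure. It is therefore bimeromorphic. For $\gamma\in\Gamma$, the flat charts $\gamma\circ\varphi\circ\gamma^{-1}$ and $\varphi$ have overlapping images, so they differ by an affine map. Thus $\gamma$ lifts to an affine map of $\mathbf C^n$. This lift normalises $\Pi$, and so it descends to the torus $\mathbf C^n/\Pi_0$. The action is Kummer. ∎
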